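# Three-dimensional mirror symmetry for quiver varieties of affine type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aganagic and Okounkov predicted that the vertex functions of mirror varieties are related by elliptic stable envelopes, and that the stable envelopes of the two varieties come from one class on their product. We prove these predictions for Nakajima varieties of cyclic quivers, with arbitrary dimension vector, framing and chamber. This includes Hilbert schemes of points in the plane and moduli of instantons of any rank on type A ALE spaces. We realize the two vertex functions as traces of compact operators that are adjoint under a pairing given by a Macdonald function.

## 1. Introduction and results

### 1.1. Previous work

The predictions appear in [AO, §1.3.1]. They have been proved in the following cases.

- Hypertoric varieties, by Smirnov and Zhou [SZ].
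- Cotangent bundles of full flag varieties, by Rimányi, Smirnov, Varchenko and Zhou [RSVZ] for stable envelopes and by Dinkins [D] for vertex functions.
- Bow varieties of finite type A, by Botta and Rimányi [BR] for stable envelopes and by Botta and Dinkins [BD] for vertex functions.

Less is known in affine type A, which contains the instanton examples of mirror symmetry [BHOO]. Koroteev and Zeitlin [KZ] compared quantum K-theory rings. Wuebben [W] recently proved the formal power series identity for vertex functions of $\mathrm{Hilb}^n(\mathbb C^2)$. Lyu and Rimányi [LR] state the stable envelope identity as a conjecture, and prove the $\hbar=0$ part of the identity it implies for factors of automorphy. They also cite work in preparation by Botta and Rimányi.

Theorem 1 below extends Wuebben's identity, by a different method, to every cyclic quiver and every framing. To my knowledge, Theorems 2 and 3 and Corollary 4 are new even for $\mathrm{Hilb}^n(\mathbb C^2)$. Affine bow varieties that are not quiver varieties are not treated here.

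### 1.2. The mirror pairs

Fix $k,r\ge1$. A *diagram* is a set $p\subset\mathbb Z^2$ that is invariant under translation by $(k,-r)$, contains all $(i,j)$ with $ri+kj\gg0$, and contains none with $ri+kj\ll0$. These are the usual Maya diagrams of level-rank duality. The cell $(i,j)$ lies in column $i$ and row $j$. Put
$$S_p(I,J)=\{(i,j)\in p: i\le I,\ j\le J\},\qquad H_p(I,J)=|S_p(I,J)|.$$
A *block* $\mathfrak B$ is a class of diagrams whose functions $H_p$ agree for $rI+kJ\gg0$.

If the cells of row $j$ lie in columns $i_1<i_2<\cdots$, then $i_n=n+c_j$ for large $n$. The *charge* $c_j$ depends only on the block, and $c_{j-r}=c_j+k$. The row determines the Young diagram
$$\nu_j=\{(m,n):1\le m\le c_j+n-i_n\}.$$
Give its box $(m,n)$ the *colour* $c_j+n-m$.

Let $0<|q|<1$ and $t=q^\tau$ be generic; $t$ is the $\hbar$ of [AO]. All variables come with chosen logarithms, and $\log$ means $\log_q$. Take variables $a_j=q^{\alpha_j}$ and $z_i=q^{\beta_i}$, with $\alpha_0=\beta_0=0$, such that
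$$\mathbf a_j=a_j/a_{j+1}\ \text{ is $r$-periodic},\qquad \mathbf z_i=z_i/z_{i+1}\ \text{ is $k$-periodic}.$$
Put $\delta=\alpha_{j-r}-\alpha_j$.

To a block we attach a Nakajima variety $X$ of the cyclic quiver $\mathbb Z/k$. The stability condition is that the framing generates. The tautological and framing bundles have characters
$$\mathcal V_i|_p=\sum_j\ \sum_{(m,n)\in\nu_j\text{ of colour }i}a_j\,t^{(m+n-1)/2},\qquad \mathcal W_i=\sum_{c_j=i}a_j. \tag{1}$$
Here $i\in\mathbb Z$ and $\mathcal V_{i+k}=q^\delta\mathcal V_i$. The torus action and polarization are specified by
$$T^{1/2}=\sum_{i\bmod k}\big(t^{-1/2}\mathcal V_i\mathcal V_{i+1}^*+t^{-1/2}\mathcal V_i\mathcal W_i^*-\mathcal V_i\mathcal V_i^*\big),\qquad TX=T^{1/2}+t^{-1}(T^{1/2})^*. \tag{2}$$

The fixed points of the torus $\mathsf A$ with coordinates $\mathbf a$ are the $r$-tuples of Young diagrams with prescribed numbers of boxes of each colour modulo $k$. Counting boxes on diagonals gives
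$$\#\{\text{weights of }\mathcal V_i|_p\text{ from rows}\le J\}=H_p(i,J)-\sum_{j\le J}\max(0,i-c_j). \tag{3}$$
Hence $X^{\mathsf A}=\mathfrak B$. Let $\mathfrak C$ be the chamber in which $\mathbf a\to0$, and let $N_p$ be the attracting part of $T_pX$.

Every cyclic quiver variety with this stability, and every chamber, arises in this way. Indeed, orient the cycle so that $q^\delta\to0$, and list the $q^{\delta\mathbb Z}$-translates of the framing weights by size. Other generic stability conditions give varieties isomorphic to these, by reflection functors [N] and transposition.

The *mirror involution* $!$ transposes diagrams and exchanges
$$k\leftrightarrow r,\qquad \alpha\leftrightarrow\beta,\qquad \tau\leftrightarrow\tau^!=1-\tau .$$
Every object has a mirror version, marked by $!$. Thus $X^!$ is the level-rank dual of $X$, and its fixed set is also $\mathfrak B$. For $k=r=1$, both varieties are $\mathrm{Hilb}^n(\mathbb C^2)$.

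### 1.3. Vertex functions and stable envelopes

Put
$$\phi(w)=(w;q)_\infty,\qquad \vartheta(w)=w^{1/2}\phi(qw)\phi(1/w),\qquad \langle w\rangle_d=(q/t)^{d/2}\frac{(tw;q)_d}{(qw;q)_d}.$$
Write $\Theta$ for the product of $\vartheta$ over a set of weights. Define $D\in\mathbb Z^k$ by $\det T^{1/2}=\prod(\det\mathcal V_i)^{D_i}$, up to a character.

A fixed quasimap assigns a degree to each box, and these degrees form reverse plane partitions $d$ on the $\nu_j$. Localization ([O], [AO, §6]) gives the vertex function
$$V_p=\sum_d\ \prod_{i\bmod k}\mathbf z_i^{\deg\mathcal V_i}\prod_{w\in T^{1/2}_p}\langle w\rangle_{\deg w}.$$
Here $\mathbf z=z_\#(t/q)^{D/2}$ in the notation of [AO]. Define
$$U_p=V_p\prod_{w\in N_p}\frac{\phi(qw)}{\phi(tw)},\qquad Z_p=q^{E_p}U_p,$$
$$E_p=\sum_{i=1}^{k}(\beta_i-\beta_{i+1})\log\det\mathcal V_i|_p+\frac{\tau^!}{2}\log\det(t^{1/2}N_p).$$
The exponent $E_p=E_p(\alpha,\tau;\beta,\tau^!)$ is bilinear in the two groups of variables. Up to a $q$-periodic factor and an exponential independent of $p$, $Z_p$ is the function $\widetilde{\mathbf V}|_p$ of [AO].

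Let $\mathrm{Stab}^-$ be the elliptic stable envelope for $-\mathfrak C$ and $T^{1/2}$. Let $\mathrm{Stab}^+$ be the one for $\mathfrak C$ and the opposite polarization. Fix their signs so that $\mathrm{Stab}^\pm(p)|_p$ is $\Theta$ of the repelling weights. Evaluate them at the Kähler argument $y\,t^{\mp D/2}$, and put
$$\mathsf S^\pm_{p,p'}(\mathbf a,y,t)=\frac{\mathrm{Stab}^\pm(p)|_{p'}}{\mathrm{Stab}^\pm(p')|_{p'}}.$$
The pole subtraction matrix of [AO] is
$$M_{p,p'}=\frac{\varpi_{p'}}{\varpi_p}\,\mathsf S^-_{p,p'}(\mathbf a,\mathbf z^{-1}q^{-D/2},t),\qquad \varpi_p=\Big(\frac{\det N_p}{\det T_p^{1/2}}\Big)^{1/2}.$$

### 1.4. Results

**Theorem 1.** The difference $E_p-E_p^!$ and the series $G=U_p/U_p^!\in\mathbb C[[\mathbf a,\mathbf z]]$ are independent of $p\in\mathfrak B$. The series $G$ is a finite product of factors $\phi(w)^{\pm1}$, where each $w$ is a constant times a monomial in $\mathbf a$ alone or in $\mathbf z$ alone. In particular,
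$$\frac{V_p}{V_p|_{\mathbf a=0}}=\frac{V_p^!}{V_p^!|_{\mathbf z=0}}.$$

**Theorem 2 (mirror symmetry of vertex functions).** As meromorphic functions of small $\mathbf a$ and $\mathbf z$,
$$G\,U_p^!=\sum_{p'}M_{p,p'}\,U_{p'} .$$

**Theorem 3 (mirror symmetry of elliptic stable envelopes).** We have $MM^!=1$. There are signs $\epsilon_p$ such that
$$\mathsf S^+_{p,p'}(\mathbf a,\mathbf z,t)=\epsilon_p\epsilon_{p'}\,\mathsf S^{!,-}_{p',p}(\mathbf z,\mathbf a^{-1},t^{-1}).$$

**Corollary 4 (duality interface).** Fix a generic $t$, and identify parameters as in Theorem 3. There is a regular section of a line bundle on the equivariant elliptic cohomology scheme of $X\times X^!$ with the following restrictions:

- to $X\times\{p\}$, the class $\epsilon_p\,\Theta(N_p^!)\,\mathrm{Stab}^+(p)$;
- to $\{p\}\times X^!$, the class $\epsilon_p\,\Theta(T_pX-N_p)\,\mathrm{Stab}^{!,-}(p)$.

Up to these signs, the existence of such a class is the definition of a mirror pair in [KS].

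The proof is inspired by the brane-by-brane dualization used in physics; see [CHM]. It uses the interlacing description of vertex functions from [DS]. The idea of deducing Theorem 3 from Theorem 2 is in [AO] and [D].

## 2. Preliminaries

### 2.1. Estimates

A *descendent* $g$ is a symmetric Laurent polynomial in the Chern roots of the $\mathcal V_i$. Inserting its value at the roots multiplied by $q^d$ defines $U_p^g$.

Each $\langle w\rangle_d$ is a product of $|d|$ factors. Up to constants and inversion, these are $(1-tq^nw)/(1-q^{n+1}w)$. They tend to constants as $n\to\pm\infty$, and they are bounded on the $q^{\mathbb Z}$-orbit of a generic $w$. The number of reverse plane partitions grows polynomially. This gives two facts.

- **(E1)** $U_p^g$ is meromorphic for all $\mathbf a\in\mathsf A$ and small $\mathbf z$. Its poles lie on divisors independent of $\mathbf z$.
- **(E2)** Along a generic sequence $(q^n\mathbf a_0,q^n\mathbf z_0)$ with $n\to+\infty$, the expansion of $U_p$ in $\mathbb C[[\mathbf a,\mathbf z]]$ is an asymptotic expansion.

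Call a function *$\mathbf a$-regular* if, for generic small $\mathbf z$, it is holomorphic on a fixed region $0<|\mathbf a_j|<\varepsilon$.

### 2.2. Cited results on vertex functions

**(H) Holonomicity** ([AO, Theorem 4], based on [O] and [OS]; see also [Z]). The $Z_p$ span the solutions of a holonomic $q$-difference system with rational coefficients. Explicitly, there are $q$-shifts $\sigma_1,\dots,\sigma_\ell$ of $(\mathbf a,\mathbf z)$ such that the matrix $(\sigma_lZ_p)$ has rank $\ell$, and every shift of the vector $Z$ is a $\mathbb C(\mathbf a,\mathbf z)$-linear combination of the $\sigma_lZ$. We do not use the further assertion that $\ell=|\mathfrak B|$.

**(P) Pole subtraction** ([AO, Theorem 5]). For every descendent $g$, the sum $\sum_{p'}M_{p,p'}U^g_{p'}$ is $\mathbf a$-regular.

To translate [AO] into this form, use
$$\frac{\vartheta(w)}{\phi(1/w)\phi(tw)}=w^{1/2}\frac{\phi(qw)}{\phi(tw)}.$$

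### 2.3. Automorphy and support

By the definition in [AO, §3.3], the ratio $\mathrm{Stab}^-(p)|_{p'}/\mathrm{Stab}^-(p)|_p$ transforms like the ratio of the values at $p'$ and $p$ of
$$\Theta(T^{1/2})\prod_i\frac{\vartheta(\zeta_i\det\mathcal V_i)}{\vartheta(\zeta_i)\vartheta(\det\mathcal V_i)},\qquad \zeta=y\,t^{D/2}.$$

Let $Q_p$ be $E_p$ with $(\mathbf z,\tau^!)$ replaced by $(y,\tau)$. The function $\vartheta(q^\omega)q^{\omega^2/2}$ changes sign under $\omega\mapsto\omega+1$. Also, $t^{1/2}T_p^{1/2}$ and $t^{1/2}N_p$ have the same weights up to inversion. It follows that
$$\widehat{\mathsf S}_{p,p'}=\mathsf S^-_{p,p'}\,q^{Q_{p'}-Q_p}$$
is $q$-periodic in $\mathbf a$ and $y$. A shift by a cocharacter $\sigma$ of the full torus, with $\zeta$ fixed, multiplies it by $\epsilon_p\epsilon_{p'}$, where $\epsilon_p=(-1)^{\langle\sigma,\varpi_p^2\rangle}$.

At $y=\mathbf z^{-1}q^{-D/2}$ we have $\log\varpi_p-Q_p=E_p$, up to a term independent of $p$. Hence
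$$M_{p,p'}=\widehat{\mathsf S}_{p,p'}(\mathbf a,\mathbf z^{-1}q^{-D/2},t)\;q^{E_{p'}-E_p}. \tag{4}$$

Put $\chi_p=E_p(\alpha,0;\beta,0)$. Summation by parts in (3) gives
$$\chi_{p'}-\chi_p=\sum_{(i,j)\bmod(k,-r)}(H_{p'}-H_p)(i,j)\,\log\mathbf z_i\,\log\mathbf a_j. \tag{5}$$

**Lemma 5.** If $M_{p,p'}\ne0$, then $H_{p'}\ge H_p$ everywhere. If also $p'\ne p$, the form (5) is nonzero and has nonnegative coefficients.

*Proof.* By stability, $\mathcal V_i$ is an equivariant quotient of a trivial bundle whose $\mathsf A$-weights are among the $a_j$. Consider the map to $\mathcal V_i$ from the sum of the weight spaces with $j>J$. Its rank is constant on each attracting cell of $-\mathfrak C$, as it is on the Schubert cells of the Grassmannian of quotients. The rank can only drop on the closure of a cell. Now use (3), the support condition for stable envelopes, and the fact that $H_p$ determines $p$. ∎

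## 3. A Macdonald function with two orders

### 3.1. Definitions

In Sections 3 and 4 we work with formal power series multiplied by exponentials of quadratic polynomials in the logarithms. Write $[u]=q^{u/2}-q^{-u/2}$.

If $q^u$ is a constant times a nontrivial monomial in the expansion variables, put
$$\kappa(u)=\kappa(-u)=q^{\tau^!u/2}\,\frac{\phi(q^{u+1-\tau/2})}{\phi(q^{u+\tau/2})}.$$
Then $\kappa(u+d)=\langle q^{u-\tau/2}\rangle_d\,\kappa(u)$ for $d\in\mathbb Z$.

Extend $\kappa$ to the constants in $\tau(\mathbb Z+\frac12)+\mathbb Z$ by this rule, starting from $\kappa=1$ on $\tau(\mathbb Z+\frac12)$. The extension is even and finite. Its only zeros are $\pm(\tau/2+d)$ with $d<0$. The $q$-binomial theorem becomes
$$\sum_{d\ge0}\kappa(\tau/2+d)\,q^{(\tau/2+d)u}=\kappa^!(u). \tag{6}$$

Let $S$ be a finite set with two total orders, $<$ and $\lhd$. Take variables $x_e=q^{\xi_e}$ and $s_e=q^{\eta_e}$ for $e\in S$. The expansion variables are $x_e/x_{e'}$ for consecutive $e<e'$, and $s_e/s_{e'}$ for consecutive $e\lhd e'$. The involution $!$ exchanges $(\xi,<)$ with $(\eta,\lhd)$. Write $|\xi|=\sum\xi_e$.

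Suppose $S'=S\sqcup C$, where $C$ comes last for $\lhd$ and the two orders agree on $C$. For $Y=q^\Xi$ indexed by $S'$ and $d\in\mathbb N^S$, put
$$\psi_d(Y)=\prod_{\substack{e\in S,\ e'\in S'\\ e\unlhd e'}}\langle Y_e/Y_{e'}\rangle_{d_e}\prod_{\substack{e,e'\in S\\ e\lhd e'}}\langle q^{d_{e'}-d_e}Y_{e'}/Y_e\rangle_{d_e}.$$
Define $P_\emptyset=1$. When $C=\{e_0\}$, define
$$P_{S'}(s\,|\,Y)=\sum_d\psi_d(Y)\prod_{e\in S}(s_e/s_{e_0})^{d_e}\,P_S(s\,|\,q^dY_S). \tag{7}$$
Finally put
$$\Phi_S=q^{(\xi,\eta)}\prod_{e\lhd e'}q^{\tau(\eta_e-\eta_{e'})/2}\cdot P_S(s\,|\,x),\qquad \Gamma_S(\xi)=\prod_{e\lhd e'}\kappa(\xi_{e'}-\xi_e-\tau/2).$$

The series $P_S(s|x)$ is $p_n(s^{-1};x^{-1}|q,t)$ of Noumi and Shiraishi, where $n=|S|$. Their eigenfunction equation [NS, Theorem 1.3], applied to the mirror series, says
$$\mathcal D^-\Phi^!_S=\Big(\sum_es_e^{-1}\Big)\Phi^!_S,\qquad \mathcal D^\pm=\sum_e\prod_{e'\ne e}\frac{[\xi_e-\xi_{e'}\pm\tau^!]}{[\xi_e-\xi_{e'}]}\exp(\pm\partial/\partial\xi_e). \tag{8}$$
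This equation determines the coefficient of $x^\gamma$ in $P_S^!$ from the lower coefficients, by division by
$$L_\gamma=\sum_es_e^{-1}(q^{-\gamma_e}-1).$$

### 3.2. Adding a column

Let $C=\{e_1<\dots<e_n\}$, let $b$ be a new variable, and put $\eta_{e_l}=b+\tau^!\big(l-\frac{n+1}2\big)$. Define
$$\mathcal K(\Xi,\xi)=q^{b(|\Xi|-|\xi|)}\,\frac{\prod_{e\in S,\,e'\in S'}\kappa(\Xi_{e'}-\xi_e)}{\prod_{e\ne e'\in S}\kappa(\xi_{e'}-\xi_e-\tau/2)},$$
$$\mathcal R^!(\eta)=\prod_{e\in S}\prod_{l=1}^{n-1}\kappa^!\big(\eta_e-b-\tau^!(l-\tfrac n2)\big)^{-1}.$$
At $\xi=\Xi_S+\tau/2+d$, the shift rule for $\kappa$ gives
$$\mathcal K(\Xi,\xi)\,\Gamma_S(\xi)=q^{b(|\Xi|-|\xi|)}\,\psi_d(Y)\,\Gamma_{S'}(\Xi)/\Gamma_C(\Xi). \tag{9}$$

**Proposition 6.** We have $\Gamma_S\Phi_S=\Gamma_S^!\Phi_S^!$. Call this function $\Psi_S(\xi,\eta)$. For $n\ge1$,
$$\sum_{\xi\in\Xi_S+\tau/2+\mathbb N^S}\mathcal K(\Xi,\xi)\,\Psi_S(\xi,\eta)=\mathcal R^!(\eta)\,\Psi_{S'}\big(\Xi,(\eta,\eta_C)\big). \tag{10}$$

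*Proof.* We first prove (10) with $\Psi$ defined as $\Gamma^!\Phi^!$. Let $\Sigma$ be the left side of (10) with $\Phi_S^!$ in place of $\Psi_S$. Apart from an exponential, it is a series in the ratios of the $Y$'s with coefficients in $\mathbb C(s)[[q^{-b}]]$.

*The equation for $\Sigma$.* Let $\Pi=\prod\kappa(\Xi_{e'}-\xi_e)$. Apply the residue theorem to the following rational function of $q^u$:
$$\prod_{e'\in S'}\frac{[u-\Xi_{e'}-\tau^!]}{[u-\Xi_{e'}]}\prod_{e\in S}\frac{[u-\xi_e-\tau/2]}{[u-\xi_e-\tau/2-\tau^!]}.$$
The result is the standard kernel identity
$$\mathcal D^-_\Xi\Pi=\mathcal D^+_\xi\Pi+\frac{[n\tau^!]}{[\tau^!]}\,\Pi.$$
It remains valid on the lattice $\xi\in\Xi_S+\tau/2+\mathbb Z^S$, since every $\langle w\rangle_d$ is regular at $w=1$. We may sum over this whole lattice, because $\Pi$ vanishes unless $d\ge0$.

The operators $\mathcal D^\pm$ are adjoint for the weight $\prod_{e\ne e'}\kappa(\xi_{e'}-\xi_e-\tau/2)^{-1}$. Indeed, when $u=\xi_e-\xi_{e'}$ increases by $1$, the factor of the pair $\{e,e'\}$ is multiplied by
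$$\frac{[u+\tau^!]}{[u]}\cdot\frac{[u+1]}{[u+1-\tau^!]}.$$
Since $q^{-b}[n\tau^!]/[\tau^!]=\sum_{e\in C}s_e^{-1}$, summation by parts shows that $\Sigma$ satisfies (8) for $S'$. No $L_\gamma$ with $\gamma\ne0$ vanishes at $(\eta,\eta_C)$, because $t$ is generic.

*The leading term of $\Sigma$.* Let $l_e$ be the number of elements of $C$ preceding $e\in S$ in the order $<$. Replace each nonconstant $\kappa$ by its leading exponential. The dependence on $\Xi$ is then the leading exponential of $\Phi^!_{S'}$. The remaining sum factors over $e\in S$, and by (6) it equals
$$h=\prod_{e\in S}\kappa^!\big(\eta_e-b-\tau^!(l_e-\tfrac n2)\big).$$
By uniqueness of the solution of (8), $\Sigma=h\,\Phi^!_{S'}$.

In $\Gamma^!_{S'}/\Gamma^!_S$, the factors containing $\eta_e$ are $\kappa^!(\eta_e-b-\tau^!(l-\frac n2))$ for $1\le l\le l_e$ and for $l_e\le l\le n-1$. The factors within $C$ equal $1$. So this ratio is $h/\mathcal R^!$, which proves (10).

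For $n=1$ we have $\mathcal R^!=1$, and (10) determines $\Psi$ recursively. By (7) and (9), $\Gamma\Phi$ satisfies the same recursion. ∎

### 3.3. Specialization

Now let $S\subset\mathbb Z^2$. Let $<$ order cells by row and then by column, and let $\lhd$ order them by column and then by row.

Call an expansion variable *inner* if it is a ratio of $x$'s within a row, or a ratio of $s$'s within a column. Call the others *outer*. Define a power series $f_S$ by
$$\Psi_S=q^{(\xi,\eta)}\,\Gamma_S(\xi)\,\Gamma_S^!(\eta)\,f_S. \tag{11}$$

**Lemma 7.** Regard $f_S$ as a series in the outer variables. Its constant term is a nonzero number. Every coefficient is a rational function of the inner variables. The denominators are products of factors $1-q^mx_e/x_{e'}$ within rows and $1-q^ms_e/s_{e'}$ within columns.

*Proof.* Fix $L$ and discard terms of outer degree greater than $L$. Write $P_S^!=\sum_\gamma c_\gamma(s)x^\gamma$.

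By (7), $c_\gamma$ is a sum of products of ratios of two binomials in a single $s_e/s_{e'}$. Its poles therefore lie on divisors $s_e/s_{e'}\in q^{\mathbb Z}$. By (8), its denominator also divides $\prod_{0<\gamma'\le\gamma}L_{\gamma'}$. The linear form $L_{\gamma'}$ is a binomial only when $x^{\gamma'}=(x_e/x_{e'})^m$, and then it vanishes at $q^ms_e/s_{e'}=1$.

Two cells in the same column lie in different rows, so for such a pair $m\le L$. Thus all poles of $c_\gamma$ within columns are cleared by
$$\Delta_L(s)=\prod_{e<e'\text{ in one column}}\ \prod_{m=1}^L(1-q^ms_e/s_{e'}).$$

Expand (7) in the outer $s$-variables, up to degree $L$. Each coefficient has degree at most $L$ in each inner $s$-variable. Hence $\Delta_LP_S^!$ involves only finitely many $s$-monomials.

By Proposition 6, $f_S$ is $P_S^!$ times an invertible series in $x$ alone. So $\Delta_Lf_S$ involves finitely many $s$-monomials. By symmetry, $\Delta_L^!f_S$ involves finitely many $x$-monomials. Therefore $\Delta_L\Delta_L^!f_S$ is a polynomial. For $L=0$, the same argument shows that it is a constant. ∎

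## 4. Proof of Theorem 1

### 4.1. The transfer matrices

Fix $p\in\mathfrak B$, and let $S=S_p(I,J)$. For the $n$-th cell $e$ of row $j$, put
$$\xi_e^I=\alpha_j+\tau\Big(n-\frac{I-c_j+1}2\Big).$$
Let $\Lambda_{I,J}$ be the set of $\lambda\in\mathbb N^S$ that increase weakly along rows. Define $\eta^J$ and $\Lambda^!_{I,J}$ by mirror symmetry. By Lemma 7, formula (11) defines a matrix
$$F_{I,J}(\lambda,\mu)=\Psi_S(\xi^I+\lambda,\eta^J+\mu),\qquad\lambda\in\Lambda_{I,J},\ \mu\in\Lambda^!_{I,J}.$$

Put $z^\lambda=\prod z_{\mathrm{col}(e)}^{\lambda_e}$ and $a^\mu=\prod a_{\mathrm{row}(e)}^{\mu_e}$. Then
$$F_{I,J}(\lambda,\mu)=F_{I,J}(0,0)\,z^\lambda a^\mu\,F^\circ(\lambda,\mu),$$
with $F^\circ(\lambda,\mu)\in\mathbb C[[\mathbf a,\mathbf z]]$. Its constant term has the form
$$u(\lambda)\,u^!(\mu)\,q^{(\lambda,\mu)},\qquad u(\lambda)\,u^!(\mu)\ne0. \tag{12}$$

Say that $\lambda\in\Lambda_{i-1,J}$ *interlaces* $\lambda'\in\Lambda_{i,J}$ if $\lambda'_e\le\lambda_e\le\lambda'_{e'}$ for all $e$. Here $e'$ is the next cell of $S_p(i,J)$ in the row of $e$, and the upper bound is omitted if there is none. Define two kinds of matrices.

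- $K_i(\lambda',\lambda)$ equals $\mathcal K(\xi^i+\lambda',\xi^{i-1}+\lambda)$, with $b=\beta_i$, if $\lambda$ interlaces $\lambda'$. Otherwise it is $0$.
- $R_j(\lambda,\lambda')$, for $\lambda\in\Lambda_{I,j-1}$ and $\lambda'\in\Lambda_{I,j}$, equals $\mathcal R(\xi^I+\lambda)$, with $b=\alpha_j$, if $\lambda'$ extends $\lambda$ by zero. Otherwise it is $0$.

Suppose $p$ contains $(i,j)$ for all $j\ge J$. Then
$$K_iF_{i-1,J}=F_{i,J}\,(R_i^!)^{\mathsf t}. \tag{13}$$
To see this, use (9) to cancel $\Gamma_{S'}(\Xi)\Gamma_S^!(\eta)$ from (10). After removing exponentials, all terms are series of the kind in Lemma 7, and finitely many $d$ contribute in each outer degree. So we may specialize. The factor $\langle Y_e/Y_{e'}\rangle_{d_e}$ of $\psi_d$ kills the terms with $\lambda_e>\lambda'_{e'}$. In the other terms all values of $\kappa$ are nonzero, so we may restore the cancelled factors.

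Choose $(I,J)$ so that every $p\in\mathfrak B$ contains the quadrant $i\ge I$, $j\ge J$. Follow the path $(I,J)\to(I+k,J)\to(I+k,J-r)$, and put
$$\mathsf T=R_{J-r+1}\cdots R_J\,K_{I+k}\cdots K_{I+1},\qquad \mathsf T^!=R^!_{I+1}\cdots R^!_{I+k}\,K^!_J\cdots K^!_{J-r+1}.$$
Equation (13) and its mirror give
$$\mathsf TF_{I,J}=F_{I+k,J-r}(\mathsf T^!)^{\mathsf t}.$$

Let $\theta$ be the product of the $(0,0)$ entries of the factors of $\mathsf T$. Write
$$\mathsf T(\lambda',\lambda)=\theta\,z^{\lambda'}\,\mathsf T^\circ(\lambda',\lambda)\,z^{-\lambda}.$$
After this normalization, each entry of $K_i$ is a series in $\mathbf a$ times
$$\prod_e(z_{\mathrm{col}(e)}/z_i)^{\lambda_e-\lambda'_e}. \tag{14}$$
So all the matrix products converge formally.

Translation by $(k,-r)$ identifies $S_p(I,J)$ with $S_p(I+k,J-r)$. It shifts $\xi$ by $\delta$ and $\eta$ by $-\delta^!$, and it preserves $F^\circ$. Hence
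$$\gamma\,\mathsf T^\circ F^\circ=F^\circ(\mathsf T^{!\circ})^{\mathsf t},\qquad \gamma=\frac{\theta\,q^{\delta^!|\xi^I|}}{\theta^!\,q^{\delta|\eta^{J-r}|}}. \tag{15}$$
Here $\eta^{J-r}$ is indexed by $S_p(I+k,J-r)$. The $(0,0)$ entry of (15) shows that $\gamma$ is a power series with constant term $1$.

### 4.2. The traces agree

**Lemma 8.** $\gamma\operatorname{Tr}\mathsf T^\circ=\operatorname{Tr}\mathsf T^{!\circ}$.

*Proof.* It suffices to prove this after substituting $\mathbf a=\varepsilon\mathbf a_0$ and $\mathbf z=\varepsilon\mathbf z_0$ for arbitrary complex $\mathbf a_0,\mathbf z_0$. Work over the completed algebraic closure of $\mathbb C((\varepsilon))$.

For $e\in S$ put $e^-=e-(k,-r)$, and set $\lambda'_{e^-}=0$ if $e^-\notin S$. By (14), $\mathsf T^\circ(\lambda',\lambda)$ vanishes unless $\lambda_e\ge\lambda'_{e^-}$ for all $e$. Its valuation is at least $\sum_e(\lambda_e-\lambda'_{e^-})$.

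Choose rational numbers $\omega_e\in(0,1)$ that increase strictly with the row of $e$. Let $B$ be the Banach space with orthonormal basis $\varepsilon^{(\omega,\lambda)}\mathbf e_\lambda$, and define
$$\mathsf u\,\mathbf e_{\lambda'}=\gamma\sum_\lambda\mathsf T^\circ(\lambda',\lambda)\,\mathbf e_\lambda.$$
In the orthonormal basis, each nonzero entry of $\mathsf u$ has valuation at least
$$\sum_e(1-\omega_e)(\lambda_e-\lambda'_{e^-})+\sum_{e:\,e^-\in S}(\omega_{e^-}-\omega_e)\lambda'_{e^-}\ \ge\ c\,|\lambda|$$
for some $c>0$. Thus $\mathsf u$ is completely continuous. Define $B^!$ and $\mathsf u^!$ in the same way, without the factor $\gamma$.

The matrix $F^\circ$ defines a continuous pairing of $B$ with $B^!$. By (15), $\mathsf u$ and $\mathsf u^!$ are adjoint.

The pairing has zero kernel on both sides. Indeed, the coefficients of a nonzero vector in the basis $\mathbf e_\lambda$ tend to zero. Scale them to have maximal norm $1$, and reduce to the residue field. By (12), a vector in the kernel would give a nontrivial finite linear relation among the distinct characters $\mu\mapsto q^{(\lambda,\mu)}$ of the semigroup $\Lambda^!_{I,J}$. This is impossible.

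We now use Serre's Riesz theory [Se]. The Fredholm determinant $\det(1-x\mathsf u)=1-x\operatorname{Tr}\mathsf u+\cdots$ is entire. For each $c\ne0$, there is an invariant decomposition $B=B_c\oplus B'_c$ with $\mathsf u-c$ nilpotent on $B_c$ and invertible on $B_c'$. The dimension of $B_c$ is the order of vanishing of the determinant at $1/c$.

Adjointness gives $B_c\perp (B^!)'_c$ and $B'_c\perp B^!_c$. Hence $B_c$ and $B_c^!$ are perfectly paired. The two Fredholm determinants therefore have the same zeros and the same constant term. Non-archimedean entire functions with these properties are equal, so the traces agree. ∎

### 4.3. The trace is the vertex function

The definition of $\mathsf T$ also makes sense if some column adds no cells. We will need this case in Section 6.

**Lemma 9.** Suppose $p$ contains all $(i,j)$ with $i\ge I$ and $j>J$. Then $\operatorname{Tr}\mathsf T^\circ=V_p$ term by term, and
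$$\theta\,q^{\delta^!|\xi^I|}\,V_p=G_0Z_p.$$
The factor $G_0$ depends only on the block and on $(I,J)$. It is an exponential times a finite product of factors $\kappa^{\pm1}$ in the variables $\mathbf a$.

*Proof.* A term of the trace is an interlacing sequence $\lambda^I,\dots,\lambda^{I+k}$. The last vector vanishes on rows $>J-r$, and on the other rows it is the translate of the first. Extend the sequence periodically, and by zero on rows that have been removed.

In row $j$ we obtain numbers $\lambda(n,i)$, one for the $n$-th cell at step $i$. They vanish for $i\gg0$, and wherever defined they satisfy
$$\lambda(n,i)\le\lambda(n,i-1)\le\lambda(n+1,i).$$
Iterating the second inequality shows that $\lambda(n,i)=0$ for $n\le i-c_j$. Call these entries *frozen*.

The other entries correspond to the boxes $(m,n)=(n-i+c_j,n)$ of $\nu_j$. The inequalities say exactly that they form a reverse plane partition. The corresponding values $q^{\xi^i_e}$ are the weights (1).

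Thus $\sum_eq^{\xi^i_e+\lambda_e^i}=\mathcal V_i+\mathcal F_i$, where the weights of $\mathcal V_i$ are multiplied by $q^d$, and
$$\mathcal F_i=\sum_{j\le J}\mathcal F_{i,j},\qquad \mathcal F_{i,j}=a_j\,\frac{[\tau\max(0,i-c_j)]}{[\tau]}.$$
These characters do not depend on $p$ or $d$. For $i\ge I$ they satisfy
$$\mathcal F_{i+1}+\mathcal F_{i-1}-(t^{1/2}+t^{-1/2})\mathcal F_i=\mathcal W_i. \tag{16}$$

Record a product $\prod\kappa(u)^{n_u}$ by the character $\sum n_uq^u$, identifying each monomial with its inverse. Omit terms that involve only frozen entries. Then $K_i$ contributes
$$\mathcal V_{i-1}\mathcal V_i^*-t^{1/2}\mathcal V_{i-1}\mathcal V_{i-1}^*+\mathcal V_i\mathcal F_{i-1}^*+\mathcal V_{i-1}\big(\mathcal F_i-(t^{1/2}+t^{-1/2})\mathcal F_{i-1}\big)^*.$$
The matrices $R_j$ contribute
$$-\mathcal V_{I+k}\sum_{J-r<j\le J}\mathcal F^*_{I+k-1,j}.$$
By periodicity, this changes the term $\mathcal V_{I+k}\mathcal F^*_{I+k-1}$ into $\mathcal V_I\mathcal F_{I-1}^*$. By (16) and (2), the total character is $t^{1/2}T^{1/2}$.

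Including the factor $q^{\delta^!|\xi^I+\lambda^I|}$, the remaining exponent is $\sum_i(\beta_i-\beta_{i+1})\log\det\mathcal V_i$, up to a term independent of $p$ and $d$. Dividing by the term with $d=0$ therefore gives the summand of $V_p$. The term with $d=0$ is $G_0Z_p/V_p$, since $t^{1/2}T_p^{1/2}$ and $t^{1/2}N_p$ agree up to inversion of weights. ∎

Lemmas 8 and 9, with the mirror of Lemma 9, give $G_0Z_p=G_0^!Z_p^!$. Comparing exponentials, and then power series with constant term $1$, proves Theorem 1. ∎

## 5. Proof of Theorem 2

We use the following rigidity principle, as in [AO, §3.5].

**(R)** Let $\rho(\mathbf a,\mathbf z)$ be meromorphic, with $\rho\,q^{E_p-E_{p'}}$ being $q$-periodic in $\mathbf a$. Suppose that, for generic small $\mathbf z$, the function $\rho$ is holomorphic on a fundamental domain for the $q$-shifts of $\mathbf a$. Then $\rho=0$ unless $\chi_{p'}=\chi_p$.

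Indeed, $\rho$ is a holomorphic section of a degree zero line bundle on $\mathsf A/q^{\mathbb Z^r}$. If $\chi_{p'}\ne\chi_p$, this bundle is nontrivial for generic $\mathbf z$.

We also note that a nonzero convergent power series in $\mathbf a$ has no zeros on some compact fundamental domain arbitrarily near $0$. To find one, translate far in a direction in which one monomial dominates.

Fix $p$. Put $W_{p'}=GU^!_{p'}$ and
$$u=\sum_{p'}M_{p,p'}U_{p'}-W_p .$$
We must show that $u=0$.

By Theorem 1, $W_{p'}$ and $U_{p'}$ have the same formal expansion. Expansion is injective on functions of either type, and it commutes with shifts. So the functions $q^{E_{p'}}W_{p'}$ satisfy the system (H). By (4), so does $q^{E_p}u$.

Choose $\ell$ fixed points $p'$ giving a nonzero minor in (H). Define $\rho_{p'}$ by the linear equations
$$q^{-E_p}\sigma_l(q^{E_p}u)=\sum_{p'}\rho_{p'}\;q^{-E_{p'}}\sigma_l(q^{E_{p'}}W_{p'}),\qquad l=1,\dots,\ell. \tag{17}$$
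The determinant of this system has the same nonzero formal expansion as the corresponding determinant for $U$.

By (H), equation (17) holds with any shift in place of $\sigma_l$. Uniqueness of its solution then shows that $\rho_{p'}q^{E_p-E_{p'}}$ is $q$-periodic in $\mathbf a$ and $\mathbf z$.

By (P), $u$ is $\mathbf a$-regular. For generic $\mathbf z$, each $W_{p'}$ is a convergent power series in $\mathbf a$. Cramer's rule and (R) show that $\rho_{p'}=0$ unless $\chi_{p'}=\chi_p$. Consequently, every $\rho_{p'}$ is a geometric progression along a generic sequence $(q^n\mathbf a_0,q^n\mathbf z_0)$.

Along this sequence, $U_p-W_p$ decays faster than every power of $|q|^n$, by (E2) and its mirror. For $p'\ne p$, Lemma 5 and (4) give $M_{p,p'}=O(|q|^{cn^2})$ with $c>0$. Thus $u$ and its shifts decay faster than every power of $|q|^n$.

The determinant of (17) is bounded below by some power of $|q|^n$. So the geometric progressions $\rho_{p'}$ also decay faster than every power, and must vanish. Hence $u=0$. ∎

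## 6. Proof of Theorem 3

Theorem 2 and its mirror give $(MM^!-1)U^!=0$. To cancel $U^!$ we need linear independence of its components. We obtain it by enlarging the quiver.

### 6.1. The identity $MM^!=1$

**Lemma 10.** Let $Y$ be a row vector of meromorphic functions with the following properties:

1. $Y_{p'}q^{E_p-E_{p'}}$ is $q$-periodic in $\mathbf a$;
2. $Y_{p'}=\delta_{p,p'}$ whenever $\chi_{p'}=\chi_p$;
3. $\sum Y_{p'}U^g_{p'}$ is $\mathbf a$-regular for every descendent $g$.

Then $Y$ is row $p$ of $M$.

*Proof.* The characters (1) separate fixed points. So we can choose descendents $g_l$ such that the square matrix $\mathbb U=(U_{p'}^{g_l})$ is generically invertible at $\mathbf z=0$.

By Lemma 5, $\det M=1$. By (P) and (E1), the function $\det\mathbb U=\det(M\mathbb U)$ is therefore holomorphic for small $\mathbf a\in\mathsf A$ and small $\mathbf z$, including $\mathbf z=0$. At $\mathbf z=0$ it has no zeros on some compact fundamental domain. The same then holds for small $\mathbf z$.

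Now (R) applies to $\rho=YM^{-1}=(Y\mathbb U)(M\mathbb U)^{-1}$. So $\rho$ is supported where $\chi_{p'}=\chi_p$. On that set $M$ restricts to the identity, by Lemma 5. Hence $\rho_{p'}=\delta_{p,p'}$. ∎

Fix $J$ and take $I$ large. In each $p\in\mathfrak B$, insert a new column between columns $I$ and $I+1$, consisting of the cells in rows $>J$. Insert its periodic translates as well. This embeds $\mathfrak B$ in a block $\widetilde{\mathfrak B}$ with $k+1$ columns per period.

Let $q^b$ be the variable of the new column. Keep the old $z_i$, and set
$$\widetilde{\mathbf a}_J=t^{-1/2}\mathbf a_J,\qquad \widetilde{\mathbf a}_j=\mathbf a_j\quad(j\not\equiv J\bmod r).$$

**Lemma 11.** For $p\in\mathfrak B$, row $p$ of $\widetilde M$ is row $p$ of $M$, extended by zero. The same holds for $\widetilde M^!$ and $M^!$.

*Proof.* *Support.* At $p$, the tautological bundles at step $I$ and at the new step have all their weights in rows $\le J$. By (3), the two corresponding values of $H_p$ at height $J$ are maximal in $\widetilde{\mathfrak B}$.

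By Lemma 5 and its mirror, any $p'$ in the support of either row has the same two values. So its new column has no cells in rows $\le J$. This column has charge $J$, so it contains all cells in rows $>J$. Thus $p'\in\mathfrak B$.

*The matrix $\widetilde M^!$.* The variety $\widetilde X^!$ is obtained from $X^!$ by adding one framing vector, of weight $q^b$, at vertex $J$. The circle scaling this vector has $X^!$ as a fixed component. For large $I$, the direction $q^b\to\infty$ lies in the closure of $\widetilde{\mathfrak C}^!$.

The added part of the polarization is $(t^!)^{-1/2}q^{-b}\mathcal V_J^!$. It is repelling for $-\widetilde{\mathfrak C}^!$. The triangle lemma [AO, §3.6] therefore shows that $\mathrm{Stab}^-(p)$ restricts on this component to the stable envelope of $X^!$ times $\Theta$ of the added part, with no shift of the Kähler argument.

That argument is $\mathbf a^{-1}t^{-D^!/2}$. It is unchanged by our substitution, since $D_J^!$ increases by one. The monomials $\varpi^!_p$ are also unchanged. This proves the claim for $\widetilde M^!$.

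*The matrix $\widetilde M$.* Apply Lemma 9 to $p'\in\mathfrak B\subset\widetilde{\mathfrak B}$, starting at $(I,J)$. The new charges are $c_j+\lfloor(J-j)/r\rfloor+1$. Our substitution therefore leaves $\xi^I$ unchanged, up to an irrelevant common translation. The later $\xi^i$ are translated by $-\tau/2$.

So the transfer matrix acquires just one new factor $K$, with $C=\emptyset$. By (9), the diagonal entries of this factor equal $q^{-b\tau|S|/2}$, which is independent of $p'$. This has two consequences.

First, $\widetilde E_{p'}-E_{p'}$ is independent of $p'\in\mathfrak B$, and so is the ratio of the $\phi$-prefactors in $\widetilde U_{p'}$ and $U_{p'}$. By (4), the entries $\widetilde M_{p,p'}$ are $q$-periodic in $y=z_Iq^{-b}$.

Second, the descendent vertices of $\widetilde X$ at $p'\in\mathfrak B$ are power series in $y$ and $\mathbf z$. They converge as in (E1). Setting $y=0$ recovers every $U^g_{p'}$, up to a common factor that is holomorphic and nonzero at $\mathbf a=0$. Here we use that the two sets of Chern roots differ only by frozen constants and rescaling.

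Apply (P) to $\widetilde X$. Cancellation of poles along a fixed divisor in $\mathbf a$ extends by analytic continuation to all small $y$ and $\mathbf z$. Put $y=q^ny_0$ with $y_0$ generic, and let $n\to\infty$. The row $(\widetilde M_{p,p'})$ stays fixed, and in the limit it satisfies condition 3 of Lemma 10. Conditions 1 and 2 follow from (4) and Lemma 5. So it equals row $p$ of $M$. ∎

Perform this enlargement successively for $J=1,\dots,r$, with new variables $b_1,\dots,b_r$. Apply Theorem 2 and its mirror to the final block. By Lemma 11,
$$\sum_{p'\in\mathfrak B}(MM^!-1)_{p,p'}\,\widetilde U^!_{p'}=0, \tag{18}$$
and the coefficients do not depend on the $b_J$.

At $\mathbf a=0$, the dependence of $\widetilde U^!_{p'}$ on these variables is through the product
$$\prod_{J=1}^r\ \prod_{w\in(t^!)^{-1/2}q^{-b_J}\mathcal V^!_J|_{p'}}\frac{\phi(qw)}{\phi(t^!w)}.$$
Shifting any $b_J$ by $1$ multiplies this product by a rational function. The ratio of two such products is not rational: the $\mathcal V_J^!$ separate fixed points, so the ratio has infinitely many zeros or poles.

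These products are therefore linearly independent. Indeed, shifting a shortest relation with rational coefficients would force one of their ratios to be rational. Hence the $\widetilde U^!_{p'}$ are linearly independent functions of the $b_J$ for generic $\mathbf a$ and $\mathbf z$. Now (18) gives $MM^!=1$.

### 6.2. Removing the shifts

Use (4) and Theorem 1, and replace $\mathbf z$ by $\mathbf zq^{-D/2}$. The identity $MM^!=1$ becomes
$$\widehat{\mathsf S}(\mathbf a,\mathbf z^{-1},t)\;\widehat{\mathsf S}^!(\mathbf zq^{-D/2},\mathbf a^{-1}q^{-D^!/2},q/t)=1 .$$

Compare the argument of the second factor with $(\mathbf z,\mathbf a^{-1},t^{-1})$. Both give the Kähler argument $\zeta=\mathbf a^{-1}t^{-D^!/2}$. We check that their equivariant arguments differ by a cocharacter shift.

By (2),
$$D_i=\operatorname{rk}\mathcal V_{i+1}-\operatorname{rk}\mathcal V_{i-1}+\operatorname{rk}\mathcal W_i.$$
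Taking the second difference of (3) gives $D_i\equiv c_i^!-c_{i+1}^!\pmod 2$. So, up to a common constant, $\beta_i$ shifts by $c_i^!/2$ modulo $\mathbb Z$, while $\tau^!$ shifts by $1$.

By (1), the logarithms of the weights of $\mathcal V_j^!$ then shift by $(j-1)/2$ modulo $\mathbb Z$, and those of $\mathcal W_j^!$ by $j/2$. All terms of the mirror of (2) therefore shift by integers. This is a cocharacter shift after a change of linearization of the tautological bundles, and such a change does not affect stable envelopes.

By Section 2.3, we may replace the second factor by $\widehat{\mathsf S}^!(\mathbf z,\mathbf a^{-1},t^{-1})$, conjugated by a diagonal matrix $\epsilon$ of signs.

By Theorem 1, up to terms independent of $p$, the forms $Q_p$ and $Q_p^!$ at these arguments are
$$E_p(\alpha,\tau;-\beta,\tau)\qquad\text{and}\qquad E_p(-\alpha,-\tau;\beta,-\tau).$$
They are equal by bilinearity. The exponentials cancel, leaving
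$$\mathsf S^-(\mathbf a,\mathbf z^{-1},t)\cdot\epsilon\,\mathsf S^{!,-}(\mathbf z,\mathbf a^{-1},t^{-1})\,\epsilon=1 .$$
Finally, the duality of opposite stable envelopes [AO, §3.7] says that $\mathsf S^-(\mathbf a,\mathbf z^{-1},t)^{-1}$ is the transpose of $\mathsf S^+(\mathbf a,\mathbf z,t)$. This proves Theorem 3. ∎

### 6.3. Proof of Corollary 4

By Theorem 3, we may define
$$\mathfrak m_{p',p}=\epsilon_p\,\Theta(N_p^!)\,\mathrm{Stab}^+(p)|_{p'}=\epsilon_{p'}\,\Theta(T_{p'}X-N_{p'})\,\mathrm{Stab}^{!,-}(p')|_p .$$
For fixed $t$, the elliptic cohomology scheme of $X\times X^!$ is finite and flat over the abelian variety $\mathcal E$ with coordinates $(\mathbf a,\mathbf z)$; see [AO, §2.3].

The first formula makes $\mathfrak m_{p',p}$ a section of $\mathcal L|_{p'}\otimes\mathcal P_p$. Here $\mathcal L$ is the line bundle of stable envelopes of $X$, and $\mathcal P_p$ comes from $\mathcal E$. The second formula similarly gives $\mathcal L^!|_p\otimes\mathcal P^!_{p'}$.

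These factors of automorphy agree, by the equality of $Q_p$ and $Q_p^!$ in Section 6.2. Hence $\mathcal P=\mathcal P_p\otimes(\mathcal L^!|_p)^{-1}$ is independent of $p$. So $\mathfrak m$ is a meromorphic section of $\mathcal L\otimes\mathcal L^!\otimes\mathcal P$.

Push this line bundle forward to a vector bundle on $\mathcal E$. Stable envelopes have no poles in the equivariant variables. The first formula therefore shows that the polar divisor of $\mathfrak m$ is pulled back from the $\mathbf z$-factor. The second shows that it is pulled back from the $\mathbf a$-factor. Hence it is empty, and $\mathfrak m$ is regular. ∎
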